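\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathcal E}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dom}{dom}

\begin{document}

\title[Translators for $K^\alpha$]{Translators for powers of the Gauss curvature below one half}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the convex translating solitons in $\R^{n+1}$ of the flow by any power $\frac13<\alpha<\frac12$ of the Gauss curvature. Up to translation there is exactly one over each product $\R^k\times\Omega$, with $1\le k\le n$ and $\Omega$ bounded and convex, and there are no others. In particular, entire translators are rotationally symmetric. For $\alpha<\frac1{n+2}$ we prove that the rescaled level sets of every translator converge to a shrinking soliton, as conjectured by B.~Choi.
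\end{abstract}

\maketitle

\section{Introduction}

This paper concerns convex hypersurfaces in $\R^{n+1}$, $n\ge2$, which move by translation under the flow $\partial_tX=-K^\alpha\nu$. After a rotation and a dilation the velocity is $e_{n+1}$. The hypersurface then bounds the epigraph of a function $u$ on a convex open set $D\subset\R^n$, with
\begin{equation}\label{eq}
\det\nabla^2u=(1+|\nabla u|^2)^{\frac{n+2}2-\frac1{2\alpha}}\ \text{ in }D,\qquad |\nabla u|\to\infty\ \text{ at each point of }\partial D.
\end{equation}
We call a smooth convex solution of \eqref{eq} a \emph{translator}, and $D$ its \emph{domain}. This includes all complete graphs. As in \cite{U2,CCK}, it also allows the hypersurface to contain part of the cylinder $\partial D\times\R$.

We always assume $0<\alpha<\frac12$, and put $q=\frac1\alpha-2>0$. The Legendre transform identifies translators with the convex solutions on all of $\R^n$ of
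\begin{equation}\label{dual}
\det\nabla^2v=(1+|z|^2)^{\frac{q-n}2}
\end{equation}
(see Section \ref{s2}), so their classification is a Liouville problem for the Monge--Amp\`ere equation. The power $\alpha=\frac1{n+2}$ corresponds to $q=n$, and $\alpha=\frac13$ to $q=1$.

Let us recall what is known. For $\alpha=\frac1{n+2}$ the translators are paraboloids \cite{Jo,Ca,Po,CY}. For $\alpha>\frac12$, Urbas \cite{U1,U2} proved that the domain is bounded, and that each bounded convex domain carries a unique translator, whose speed depends on the domain. Below $\frac12$ the domain has infinite volume. Jian and Wang \cite{JW} constructed infinitely many non-congruent translators in this range, and showed that all translators are entire when $\alpha<\frac1{n+1}$. For $n=2$ and $\alpha<\frac14$, B.~Choi, K.~Choi and Kim \cite{CCK,CCK2,CCK3} obtained a full classification, using the two-dimensional theory of Daskalopoulos and Savin \cite{DS}. For $\alpha<\frac1{n+2}$ and any $n$, B.~Choi \cite{Ch} constructed translators whose level sets approach a given shrinking soliton of the flow by $K^{\alpha/(1-\alpha)}$ in $\R^n$. He conjectured that every translator is asymptotic to such a soliton, and further that it belongs to one of his families. The classification for $\alpha\le\frac12$ is recorded as an open question in \cite{Ch}. As far as we know it had not been achieved for any $\alpha\in(\frac1{n+2},\frac12]$, even for surfaces.

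Here we solve this problem for $\frac13<\alpha<\frac12$ in all dimensions (Theorem \ref{main}). The domains of translators are precisely the products $\R^k\times\Omega$ with $1\le k\le n$ and $\Omega$ bounded. The domain determines the translator up to translation, so the only entire translator is the rotationally symmetric one. No growth or symmetry is assumed. The bound $\frac13$ cannot be lowered in general, since for $n=2$ and $\alpha<\frac13$ the examples of \cite{JW} all have domain $\R^2$.

The strategy is that of Andrews, Guan and Ni \cite{AGN} for closed hypersurfaces, with the height of a level set in place of time. In their work a monotone entropy controls the shape, the base point is shown to stay well inside, and limits of constant entropy are solitons. Our monotone quantity is the one found by Collins and Tong \cite{CT} in optimal transport (see also \cite{JMSTX} for monotonicity in the Monge--Amp\`ere obstacle problem). Up to a bounded error it is a multiple of the entropy of \cite{AGN}, evaluated on the level sets (Proposition \ref{compare}). The central step is the counterpart of their lemma on the entropy point: the tip of the translator stays in the interior of the rescaled level sets (Theorem \ref{C0}). The usual theory of sections does not give this, because for $q<1$ the right side of \eqref{dual} is not doubling on all ellipsoids, and the level sets may collapse. The estimate yields round blow-down limits, and then the shape of the domain (Theorem \ref{shape}). Uniqueness (Theorem \ref{unique}) and existence (Proposition \ref{exist}) need no regularity of $\partial\Omega$.

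In the last section we apply the same estimates to smaller powers. For $\frac1{n+2}<\alpha<\frac12$, a translator is rotationally symmetric unless its level sets degenerate (Theorem \ref{rigid}). For $\alpha<\frac1{n+2}$ we prove the first assertion of Choi's conjecture (Theorem \ref{sub}). We do not treat its second assertion, the endpoint $\alpha=\frac12$, or the degenerating translators with $\frac1{n+2}<\alpha\le\frac13$.

\section{The Legendre transform and the level sets}\label{s2}

We write $H_P$ for the support function of a convex set $P$, and $P^\circ=\{H_P\le1\}$. The notation $a\approx b$ means $cb\le a\le Cb$ with positive constants. Let $\mu=(1+|z|^2)^{(q-n)/2}dz$. Basic facts on the Monge--Amp\`ere measure $\mathrm{MA}(v)(A)=|\partial v(A)|$ can be found in \cite{Gu}. We use Caffarelli's theorems \cite{C1,C2} in the following form. Where $\mathrm{MA}(v)$ has a smooth positive density, a contact set of $v$ with a supporting plane has no extreme point unless it is a singleton, and strictly convex solutions are smooth, with interior estimates.

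Extend a translator $u$ to a closed convex function, equal to $+\infty$ outside $\overline D$, and let $v$ be its conjugate. By \cite[Theorem 26.5]{Ro}, $\nabla u$ maps $D$ bijectively onto the interior $G$ of $\dom v$, and $v$ has no subgradient outside $G$. Equation \eqref{dual} holds on $G$.

\begin{lemma}
We have $G=\R^n$.
\end{lemma}

\begin{proof}
Move the origin to a point of $G$ and subtract an affine function, so that $v\ge v(0)=0$. The density of $\mu$ remains comparable to $(1+|z|)^{q-n}$, so $\mu(S)\le C\mu(S/2)$ for all Borel sets $S$. Suppose $z_1\in\partial G$. Choose $\delta\in(0,1)$ with $-\delta z_1\in G$, and $p_1$ with $p_1\cdot z\le p_1\cdot z_1=1$ on $G$. For $0<\e<\frac12$ let $z_\e=(1-\e)z_1$. Take $h$ so large that $v\le h/2$ at $z_\e$ and $-\delta z_1$, and let $S$ be the bounded set $G\cap\{v<h\}$.

Convexity gives $\nabla v(S/2)\subset2hS^\circ$. If $p$ is interior to $\frac h2(S-z_\e)^\circ$, then $v-p\cdot z$ attains its minimum where $v<h$, so $p\in\nabla v(S)$. Hence $|(S-z_\e)^\circ|\le C|S^\circ|$. But $(S-z_\e)^\circ$ contains $p_1/\e$ and $\frac\delta2S^\circ$, and therefore contains $\frac\delta4S^\circ+tp_1$ for all integers $0\le t\le\frac1{2\e}$. These sets are disjoint, since $-\delta^{-1}\le p\cdot z_1\le2$ on $S^\circ$. For small $\e$ this is a contradiction.
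\end{proof}

Conversely, the conjugate of a smooth convex solution of \eqref{dual} on $\R^n$ is a translator. Unless stated otherwise we translate so that $\min u=u(0)=0$, or equivalently $\min v=v(0)=0$.

The existence proof needs a slightly larger class. Call a closed convex function $u\ge u(0)=0$ \emph{admissible} if its sublevel sets are compact and $\nabla u$ pushes Lebesgue measure on $\dom u$ forward to $\mu|_{B_\rho}$, for some $0<\rho\le\infty$. Put
\[
P_h=\{u\le h\},\qquad R_h=\diam P_h,\qquad r_h=h/R_h,\qquad Q_h=P_h/R_h.
\]
Since $P_h\subset P_{\lambda h}\subset\lambda P_h$ for $\lambda\ge1$, both $R_h$ and $r_h$ are nondecreasing. For a translator both tend to infinity, because $\mu$ has infinite mass and $v$ is finite. If $q<1$ and $e$ is a unit vector, polar coordinates give
\begin{equation}\label{slab}
\mu\{|z\cdot e|\le s\}\le Cs^q,\qquad \mu\{|z\cdot e|\le s,\ |z|\ge T\}\le CsT^{q-1}.
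\end{equation}
This finiteness is the reason for the condition $\alpha>\frac13$.

\begin{lemma}\label{vol}
Let $u$ be admissible.
\begin{enumerate}
\item[(i)] For every $p_0\in P_h$,
\[
\mu(B_\rho\cap hP_h^\circ)\le|P_h|\le2^n\mu\big(2h(P_h-p_0)^\circ\big).
\]
In particular $|P_h|\ge cr_h^q$ if $1\le r_h\le\rho$.
\item[(ii)] Suppose that $q<1$, or that $r_h\ge1$ and $Q_h$ contains a ball of radius $\iota$. Then
\[
|P_h|\le Cr_h^q,\qquad \big|P_h\cap\{|\nabla u|\ge Tr_h\}\big|\le\e(T)\,r_h^q,
\]
where $\e(T)\to0$ as $T\to\infty$. Both $C$ and $\e(\cdot)$ depend only on $n$, $q$ and, in the second case, $\iota$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) If $z=\nabla u(p)$ and $u(p)>h$, then $p'=hp/u(p)$ lies in $P_h$ and $z\cdot p'\ge h$. So $z$ is not interior to $hP_h^\circ$, which gives the first inequality. If $p\in\frac12(P_h+p_0)$, then $p+\frac12(P_h-p_0)\subset P_h$, so $\nabla u(p)\in2h(P_h-p_0)^\circ$. This gives the second.

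(ii) If $q<1$, let $p_0$ be the midpoint of a diameter of $P_h$, with direction $e$. The volume bound follows from (i) and \eqref{slab}. The set $(1-\delta)P_h+\delta p_0$ omits at most a fraction $n\delta$ of $P_h$, and on it $|\nabla u\cdot e|\le2r_h/\delta$. Thus we may take $\e(T)=C\inf_{0<\delta<1}(\delta+\delta^{-1}T^{q-1})$. In the second case let $p_0$ be the centre of the inscribed ball. On the same set we then have $|\nabla u|\le r_h/(\iota\delta)$.
\end{proof}

\section{The entropy and its monotonicity}\label{s3}

Because level sets may collapse, we work in $\R^k$ for any $k\ge1$, and set
\[
\gamma=1+\frac qk,\qquad\kappa=\frac q\gamma=\frac{kq}{k+q}.
\]
Let $f=(a+|z|^2)^{(q-k)/2}$ with $a\in\{0,1\}$. Let $v\in C^1(\R^k)$ be convex with $v\ge v(0)=0$, and suppose that away from the origin $v$ is smooth with $\det\nabla^2v=f$. Put $W=z\cdot\nabla v$, and define the \emph{entropy} by
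\[
\E(h)=\kappa\log h-\log Z(h),\qquad Z(h)=\int_{\{W\le h\}}f\,dz.
\]
The following formula is due to Collins and Tong \cite[Section 3]{CT}. We include the computation since our densities need not satisfy their standing hypotheses.

\begin{proposition}\label{mono}
Let $dm=f|\nabla W|^{-1}d\mathcal H^{k-1}$ on $\{W=h\}$, and $|\zeta|_*^2=\zeta\cdot(\nabla^2v)^{-1}\zeta$. Then
\begin{equation}\label{monoeq}
(k+q)^2Z(h)\,h\E'(h)=\int\big|k\nabla^2v\,z-q\nabla v\big|_*^2\,dm+k^2(q-k)\int_{\{W\le h\}}\frac{af\,dz}{a+|z|^2}.
\end{equation}
If $a=0$, then $\E$ is nondecreasing, and it is constant only if $v$ is homogeneous of degree $\gamma$.
\end{proposition}

\begin{proof}
We have $W\ge v$, and $z\cdot\nabla W=W+\nabla^2v(z,z)>0$ for $z\ne0$. So $\{W=h\}$ is a smooth compact hypersurface, and $Z'=\int dm$. The divergence theorem for the field $fz$ gives
\[
hZ'+\int\nabla^2v(z,z)\,dm=qZ+(k-q)\int_{\{W\le h\}}\frac{af\,dz}{a+|z|^2}.
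\]
In the variable $p=\nabla v$ we have $f\,dz=dp$ and $W=p\cdot\nabla v^*(p)$. The divergence theorem for the field $p$ therefore gives $hZ'+\int|\nabla v|_*^2\,dm=kZ$. The first integrand in \eqref{monoeq} equals $k^2\nabla^2v(z,z)+q^2|\nabla v|_*^2-2kqh$, and \eqref{monoeq} follows. This integrand vanishes identically exactly when $\nabla v$ is homogeneous of degree $q/k$.
\end{proof}

Let $\beta=\frac1{1+q}=\frac\alpha{1-\alpha}$. The entropy of \cite{AGN} for the flow by $K^\beta$ in $\R^n$ is
\[
\E_\beta(P)=\sup_{p_0\in P}\ -\frac1q\log\Big(\frac1{|\mathbb S^{n-1}|}\int_{\mathbb S^{n-1}}H_{P-p_0}^{-q}\Big)\le\log\diam P.
\]
For bodies with the volume of the unit ball, \cite[Proposition 2.7]{AGN} bounds the ratio of diameter to inradius in terms of an upper bound on $\E_\beta$ if $q<n$, and in terms of a lower bound on $\E_\beta$ if $q>n$.

\begin{proposition}\label{compare}
Let $u$ be a translator, so that $k=n$ and $a=1$. Let $\hat P_h$ be $P_h$ rescaled to the volume of the unit ball. Then $\E(h)=\kappa\,\E_\beta(\hat P_h)+O(1)$ as $h\to\infty$.
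\end{proposition}

\begin{proof}
Since $u(p)\le p\cdot\nabla u(p)\le u(2p)$, we have $Z(h)\approx|P_h|$. Once $r_h\ge1$, polar coordinates give $\mu(h(P_h-p_0)^\circ)\approx h^q\int H_{P_h-p_0}^{-q}$, and likewise with $2h$ on the left. Lemma \ref{vol}(i) now shows that $\inf_{p_0}\int H_{P_h-p_0}^{-q}\approx h^{-q}|P_h|$. Hence $\E_\beta(\hat P_h)=\log h-(\frac1q+\frac1n)\log|P_h|+O(1)$.
\end{proof}

If $H$ is positive and homogeneous of degree one, then on $\mathbb S^{k-1}$
\begin{equation}\label{hom}
\det\nabla^2(H^\gamma)=\gamma^k(\gamma-1)H^{1+q}S[H],\qquad S[H]=\det(\bar\nabla^2H+H\bar g).
\end{equation}
So homogeneous solutions with $a=0$ correspond to shrinking solitons $K^\beta=cH$ in $\R^k$. For $\beta>\frac1{k+1}$, that is for $q<k$, every smooth closed strictly convex shrinking soliton is a sphere. This is the theorem of Brendle, Choi and Daskalopoulos \cite{BCD}, and of Andrews \cite{A2} for $k=2$.

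\begin{proposition}\label{liou}
Let $q<k$, and let $v$ be convex on $\R^k$ with $\mathrm{MA}(v)=|z|^{q-k}dz$ and $v\approx|z|^\gamma$. Then $v$ is a multiple of $|z|^\gamma$.
\end{proposition}

\begin{proof}
For $k=1$ integrate twice. In general, the contact sets of $v$ are compact, so by Caffarelli's theorems $v$ is strictly convex, and smooth away from $0$. It is differentiable at $0$ because $\gamma>1$. Its entropy is monotone, and bounded since $W\approx|z|^\gamma$.

The functions $\lambda^{-\gamma}v(\lambda z)$ satisfy the same hypotheses and have entropy $\E(\lambda^\gamma h)$. As $\lambda\to0$ or $\lambda\to\infty$ they subconverge in $C^1_{\rm loc}$ to solutions with constant entropy. These are homogeneous, so both equal the radial solution. Thus $\E$ has the same limit at $0$ and $\infty$. It is therefore constant, and $v$ is itself homogeneous and radial.
\end{proof}

\section{$C^0$-estimates for blow-down limits}\label{s4}

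In this section $u$ is a translator. We assume either that $q<1$, or that the inradius of $Q_h$ is bounded below as $h\to\infty$. By Lemma \ref{vol}, $|P_h|\approx r_h^q$ for large $h$.

If $0\in P\subset P'$ are convex bodies, then $|P'|/|P|\ge c\diam P'/\diam P$. To see this, place disjoint translates of $\frac12P$ along a long segment in $\frac12P'$. It follows that $R_{\lambda h}\le C\lambda^{q/(1+q)}R_h$ for $\lambda\ge1$. Given $h_i\to\infty$, the conjugate functions
\[
u_i(p)=h_i^{-1}u(R_{h_i}p),\qquad v_i(z)=h_i^{-1}v(r_{h_i}z)
\]
therefore satisfy $0\le v_i\le C(1+|z|^{1+q})$. A subsequence of $v_i$ converges locally uniformly to a function $\bar v$, which we call a \emph{blow-down}. If $\bar u$ is its conjugate, then $\{u_i\le s\}\to\{\bar u\le s\}$ in Hausdorff distance for each $s>0$. This is seen from the support function $\inf_{t>0}(s+v_i(t\theta))/t$ of $\{u_i\le s\}$.

Let $V$ be the span of $Q=\{\bar u\le1\}$, let $k=\dim V$, and let $\pi$ be the orthogonal projection onto $V$. Since $\dom\bar u\subset V$, we have $\bar v=\bar v\circ\pi$, and we regard $\bar v$ as a function on $V$. The image of $\mu_\infty=|z|^{q-n}dz$ under $\pi$ is $\mu_V=c|x|^{q-k}dx$. The constant is finite because $k<n$ only when $q<1$. Let $\sigma$ be the image of $\mu_V$ under $\nabla\bar v$.

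\begin{lemma}\label{conc}
If $A\subset V$ is compact, $p\in\dom\bar u$ and $0<t<1$, then
\[
\sigma\big((1-t)A+tp\big)\ge(1-t)^n\sigma(A).
\]
\end{lemma}

\begin{proof}
The densities of $\mu_i=(r_{h_i}^{-2}+|z|^2)^{(q-n)/2}dz$ converge in $L^1_{\rm loc}$ to that of $\mu_\infty$. The map $\nabla v_i$ pushes $\mu_i$ to a multiple of Lebesgue measure on $\dom u_i$. Let $A'\subset\R^n$ be a compact subset of $(\nabla\bar v)^{-1}(A)$ on which $\nabla v_i\to\nabla\bar v$ uniformly. Choose $p_i\to p$ with $u_i(p_i)$ bounded.

The sets $(1-t)\nabla v_i(A')+tp_i$ lie in $\{u_i\le s\}$ for a fixed $s$. Their preimages $A_i$ under $\nabla v_i$ satisfy $\mu_i(A_i)=(1-t)^n\mu_i(A')$. By Lemma \ref{vol}(ii), $\mu_i(A_i\setminus B_T)\to0$ as $T\to\infty$, uniformly in $i$. Almost every point lying in infinitely many $A_i$ is mapped by $\nabla\bar v$ into $(1-t)A+tp$. Fatou's lemma gives $\sigma((1-t)A+tp)\ge(1-t)^n\mu_\infty(A')$. By Egorov's theorem the supremum of $\mu_\infty(A')$ is $\sigma(A)$.
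\end{proof}

The next lemma is Caffarelli's localization argument \cite{C1}, in the form adapted to doubling measures by Jhaveri and Savin \cite{JS}.

\begin{lemma}\label{loc}
If $\Sigma_p=\{x\in V:p\in\partial\bar v(x)\}$ has more than one point, then it is a cone with vertex $0$ which contains no line.
\end{lemma}

\begin{proof}
It contains no line because $\dom\bar u$ has interior in $V$. By \cite[Theorems 18.5 and 18.6]{Ro} it suffices to exclude an exposed point $x_0\ne0$. Suppose that $l\cdot(x-x_0)<0$ on $\Sigma_p\setminus\{x_0\}$. For small $a>0$, the cap $\Sigma_p\cap\{l\cdot(x-x_0)\ge-2a\}$ is compact, avoids $0$, and contains a point with $l\cdot(x-x_0)=-a$. Put
\[
\varphi=\e\big(l\cdot(x-x_0)+2a\big)-\big(\bar v(x)+\bar u(p)-p\cdot x\big),\qquad S=\{\varphi>0\}.
\]
As $\e\downarrow0$ the sets $\overline S$ decrease to the cap. Hence $\eta=\sup_Sl\cdot(x-x_0)\to0$. For small $\e$ the density of $\mu_V$ is comparable to $1$ on $S$, and $\varphi\le3a\e$, while $\varphi(x_0)=2a\e$.

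Choose a centred ellipsoid $E$ with $x_1+E\subset\overline S\subset x_1+kE$. Put $Y=a\e E^\circ$ and $p_\e=p+\e l$. By concavity of $\varphi$, $\nabla\bar v\in p_\e+6Y$ on $x_1+\frac12E$. Thus $\sigma(p_\e+6Y)\ge c\mu_V(S)$. Let
\[
T_t=p_\e+\tfrac1{2k}Y+tl,\qquad 0\le t\le\frac{a\e}{2\eta}.
\]
For $p'\in T_t$ we have $(p'-p_\e)\cdot(x-x_0)\le\frac32a\e$ on $S$. So $\bar v-p'\cdot x$ attains its minimum, and only in $S$. Therefore $T_t\subset\dom\bar u$ and $\sigma(\bigcup T_t)\le\mu_V(S)$.

For $t\le a\e/(4\eta)$ and $\tau=1-\frac1{12k}$ we have $T_t=(1-\tau)(p_\e+6Y)+\tau(p_\e+tl/\tau)$. Lemma \ref{conc} gives $\sigma(T_t)\ge c\mu_V(S)$. Finally $H_E(l)\ge a/(2k)$, so $T_t$ and $T_{t'}$ are disjoint when $|t-t'|>2\e$. We obtain $a/\eta\le C$, a contradiction.
\end{proof}

Let $\mathcal Q$ be the compact set of Hausdorff limits of $Q_h$ as $h\to\infty$. From now on $k$ is the \emph{least} dimension of a member of $\mathcal Q$, and $\mathcal Q_0$ is the compact subset of members of dimension $k$.

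\begin{theorem}\label{C0}
There is $c>0$ such that each $Q\in\mathcal Q_0$ contains the ball of radius $c$ about the origin in its span.
\end{theorem}

The corresponding fact for the entropy point, \cite[Lemma 2.5]{AGN}, rests on a reflection argument of Guan and Ni \cite{GN}. Here there is no first variation identity to contradict. We use instead Alexandrov reflection, in the dual form of Chow and Gulliver \cite{CG}.

\begin{proof}
By compactness it suffices to show that $0$ is in the relative interior of every $Q\in\mathcal Q_0$. Consider a blow-down with $Q\in\mathcal Q_0$. Each set $\{\bar u\le s\}$, rescaled to diameter one, belongs to $\mathcal Q_0$. We note two consequences of Lemma \ref{conc}.

First, $\partial\bar v(0)=\{\bar u=0\}$ is the single point $0$. Otherwise a dilate of it would lie in $\mathcal Q_0$, and so it would have interior in $V$. That interior is $\sigma$-null, whereas Lemma \ref{conc} shows that $\sigma$ charges every neighbourhood of a point of $\dom\bar u$. By Lemma \ref{loc} it follows that
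\begin{equation}\label{single}
\Sigma_p\text{ has at most one point if }p\ne0.
\end{equation}
Second, $\dom\bar u$ is unbounded. Indeed $\sigma$ is finite near interior points of $\dom\bar u$, so Lemma \ref{conc} would otherwise give $\sigma(V)<\infty$.

\emph{Step 1: reduction to a cone.} Suppose some member of $\mathcal Q_0$ has $0$ on its relative boundary. Such members form a compact set, on which the solid angle at $0$ is lower semicontinuous. Choose $Q$ with least solid angle, and a corresponding blow-down. Let $\mathcal C$ be the closed cone generated by $Q$, so that $\dom\bar u\subset\mathcal C\ne V$. As $s\to\infty$, the rescaled sets $\{\bar u\le s\}$ subconverge to a member of $\mathcal Q_0$ which lies in the recession cone of $\overline{\dom\bar u}$. By minimality this recession cone is all of $\mathcal C$. Hence $\overline{\dom\bar u}=\mathcal C$.

For $b\in\operatorname{Int}\mathcal C$ and compact $A\subset\mathcal C$, apply Lemma \ref{conc} with $p=b/t$ and let $t\to0$. This gives $\sigma(A)\le\sigma(A+b)<\infty$. The mollifications of $\sigma$ are thus nondecreasing along $\mathcal C$, and hence locally uniformly bounded. So
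\begin{equation}\label{dens}
\sigma=g\,dp,\qquad g(p+b)\ge g(p)\quad\text{for all }b\in\mathcal C.
\end{equation}

The set $\Sigma_0=\{\bar v=0\}$ contains the polar cone of $\mathcal C$. It is a cone by Lemma \ref{loc}, so the two coincide. Let $e$ be the unit vector towards the point of $\operatorname{conv}(\Sigma_0\cap\partial B_1)$ nearest the origin. Then $e\in\Sigma_0$, and $e\cdot x>0$ on $\Sigma_0\setminus\{0\}$. Thus $\bar v$ is nonincreasing in the direction $e$, and $-e\in\mathcal C$. Write $x^*=x-2(x\cdot e)e$ and $B^+=\{x\in V:|x|<1,\ x\cdot e>0\}$.

\emph{Step 2.} We claim that for some $\delta>0$,
\begin{equation}\label{refl}
\bar v(x^*)-\bar v(x)\ge\delta\,x\cdot e
\end{equation}
on $\partial B^+$. Otherwise there are unit vectors $x_i\to x$ with $x_i\cdot e>0$ and $(\bar v(x_i^*)-\bar v(x_i))/(x_i\cdot e)\to0$. Let $p_i$ be a subgradient at the midpoint of $x_i$ and $x_i^*$. The quotient is at least $-p_i\cdot e\ge0$. So in the limit there is a subgradient $p$ at $x'=\frac12(x+x^*)$ with $p\cdot e=0$. The ray $x'+\R_+e$ then lies in $\Sigma_p$. By \eqref{single}, $p=0$, and $x'\in\Sigma_0\cap e^\perp=\{0\}$. Thus $x=e$, and the quotient tends to $\bar v(-e)>0$, a contradiction.

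\emph{Step 3.} We claim that \eqref{refl} holds throughout $B^+$. Suppose that $\bar v(x)-\bar v(x^*)+\delta x\cdot e$ has maximum $M>0$ there. For small $\e>0$ the open set
\[
G=\{x\in B^+:(1+\e)\bar v(x)>\bar v(x^*)-\delta x\cdot e+M/2\}
\]
is nonempty and compactly contained in $B^+$. Both sides of the defining inequality are convex, and they agree on $\partial G$. So every subgradient of the left side in $G$ is a subgradient of the right side somewhere in $G$. With $A=\partial\bar v(G)$, this says that $\Phi(A)\subset\partial\bar v(G^*)$, where
\[
\Phi(p)=\big((1+\e)p+\delta e\big)^*=p+\e p-\big(2(1+\e)p\cdot e+\delta\big)e.
\]
If $p\in\partial\bar v(x)$ with $x\in G$, then $\bar v(x^*)\ge\bar v(x)-2(p\cdot e)(x\cdot e)$. For small $\e$ this gives $2p\cdot e+\delta>M/4$, and then $2(1+\e)p\cdot e+\delta>0$. Hence $\Phi(p)-p\in\mathcal C$ on $A$. By \eqref{dens} and \eqref{single},
\[
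(1+\e)^k\mu_V(G)\le(1+\e)^k\sigma(A)\le\sigma(\Phi(A))\le\mu_V(G^*)=\mu_V(G),
\]
which is absurd.

Now \eqref{refl} gives $\bar v(-te)\ge\delta t$ for $0<t<1$. This contradicts $\partial\bar v(0)=\{0\}$.
\end{proof}

\begin{corollary}\label{round}
A blow-down with $Q\in\mathcal Q_0$ satisfies $\mathrm{MA}(\bar v)=c|x|^{q-k}dx$ and $\bar v\approx|x|^\gamma$ on $V$. If $q<k$, then $\bar v$ is a multiple of $|x|^\gamma$ and $Q=\frac12B^V$, where $B^V$ is the closed unit ball of $V$.
\end{corollary}

\begin{proof}
The diameter $d_s$ of $\{\bar u\le s\}$ tends to infinity, so Theorem \ref{C0} gives $\dom\bar u=V$. The argument for \eqref{dens} now shows that $\sigma$ is translation invariant. Contact sets are compact, hence singletons by Lemma \ref{loc}, and the equation follows. The proof of Lemma \ref{vol}(i), with $p_0=0$, then gives $d_s^k\approx(s/d_s)^q$. Hence $\bar u\approx|p|^{1+k/q}$ and $\bar v\approx|x|^\gamma$. Now apply Proposition \ref{liou}.
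\end{proof}

\section{The shape of the domain}\label{s5}

In this section $q<1$. We show that once a level set is thin, its short directions almost stop growing. X.-J.~Wang \cite{Wa} discovered an effect of this kind for mean curvature flow. Here it comes from \eqref{slab}.

\begin{lemma}\label{freeze}
Let $u$ be admissible, and let $V$ be a subspace of dimension $1\le k<n$, with projection $\pi$. Put $F_h=P_h\cap V^\perp$, and suppose that $\pi(Q_h)\supset\frac15B^V$. Then $|P_h|\approx R_h^k|F_h|$, where $|F_h|$ is the $(n-k)$-dimensional volume. If also $1\le r_h\le\rho$ and $\diam F_h\le\e R_h$ with $\e\le1$, then
\begin{equation}\label{fr}
|F_{2h}|\le(1+C\e^\theta)|F_h|,\qquad\theta=\frac{1-q}{k+2}.
\end{equation}
Moreover, $Q_h$ lies within distance $C\e$ of the span of any $k$ of its points which project to $\frac15$ times an orthonormal basis of $V$. The constants depend only on $n$ and $q$.
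\end{lemma}

\begin{proof}
Write $R=R_h$ and $r=r_h$. If $\xi\in V$ and $|\xi|\le\delta R$, then $P_h$ contains a point over $-\xi/(5\delta)$. By convexity, the fibre of $P_h$ over $\xi$ lies in a translate of $(1+5\delta)F_h$. With $\delta=1$ this gives $|P_h|\le CR^k|F_h|$. The reverse bound follows from $\frac12F_h+\frac12P_h\subset P_h$. We also see that the fibres of $P_{2h}\subset2P_h$ have diameter at most $12\e R$.

Choose $b\in P_h$ with $|b|\ge R/2$, and for $0<\delta\le\frac12$ let
\[
N=(1-\delta)F_{2h}+\delta\big(\tfrac14b+\tfrac12P_h\big).
\]
For $p\in N$ we have $p\pm\delta b/4\in P_{2h}$, so $|\nabla u(p)\cdot b|\le16|b|r/\delta$. The fibre through $p$ contains a point where $u\le h/2$. So if $p\notin P_h$, then $|\nabla u(p)|\ge r/(24\e)$. By \eqref{slab} and Lemma \ref{vol}(i),
\[
|N\setminus P_h|\le C\delta^{-1}\e^{1-q}r^q\le C\delta^{-1}\e^{1-q}R^k|F_h|.
\]
On the other hand, $\pi(N)\subset\delta RB^V$ has measure at least $c(\delta R)^k$, and each fibre of $N$ contains a translate of $(1-\delta)F_{2h}$. Therefore
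\[
(1-\delta)^{n-k}|F_{2h}|-(1+5\delta)^{n-k}|F_h|\le C\delta^{-k-1}\e^{1-q}|F_h|.
\]
Taking $\delta=\frac12\e^\theta$ gives \eqref{fr}.

Finally, let $p_l^\pm\in P_h$ lie over $\pm\frac R5e_l$, where $e_1,\dots,e_k$ is an orthonormal basis of $V$. Then $p_l^++p_l^-\in2F_h$ has length at most $2\e R$. Any $p\in P_h$ can be moved into $(1+5k)F_h$ by adding, for each $l$, one of $p_l^\pm$ with a coefficient in $[0,5]$. So $p$ is within $C\e R$ of the span of the $p_l^+$.
\end{proof}

When $k=n$ in what follows, $\Omega$ is a point, $|\Omega|=1$, and the variable $y$ is absent.

\begin{theorem}\label{shape}
Let $u$ be a translator with $q<1$. After a rotation, $D=\R^k\times\Omega$ with $1\le k\le n$ and $\Omega$ bounded. Writing $z=(x,y)\in\R^k\times\R^{n-k}$, we have
\begin{equation}\label{asym}
v(x,y)=c_0|x|^\gamma+H_\Omega(y)+o(|x|^\gamma+|y|)\qquad\text{as }z\to\infty,
\end{equation}
where $c_0>0$ depends only on $n$, $k$, $q$ and $|\Omega|$.
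\end{theorem}

\begin{proof}
Let $k$ be as in Theorem \ref{C0}. If $k=n$, then $Q_h$ converges to a centred ball, and $D=\R^n$. Suppose $k<n$. Corollary \ref{round} and compactness give the following fact:
\begin{itemize}
\item[$(*)$] if $h$ is large and $Q_h$ lies in a small enough neighbourhood of a $k$-dimensional subspace $V$, then $Q_h$ is as close as we wish to $\frac12B^V$.
\end{itemize}
Given a small $\e$, choose a large $h_0$ and a subspace $V$ with $d_{\mathcal H}(Q_{h_0},\frac12B^V)\le\e$. Let $h_i=2^ih_0$. We show by induction that
\begin{equation}\label{ind}
d_{\mathcal H}\big(Q_{h_i},\tfrac12B^V\big)\le\tfrac14,\qquad|F_{h_i}|\le2|F_{h_0}|.
\end{equation}
Assume this for all indices $l\le i$. Then $\diam F_{h_l}\le C\diam F_{h_0}\le C\e R_{h_0}$. Also $R_{h_l}^k|F_{h_0}|\approx|P_{h_l}|\approx(h_l/R_{h_l})^q$, so $R_{h_l}\approx2^{lq/(k+q)}R_{h_0}$. Thus Lemma \ref{freeze} applies at height $h_l$ with $\e_l=C\e2^{-lq/(k+q)}$. Multiplying the inequalities \eqref{fr} gives the second part of \eqref{ind} for $i+1$.

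Let $L_l$ be a subspace supplied by the lemma at height $h_l$. Its spanning vectors are uniformly independent and lie in $2Q_{h_{l+1}}$. So the angle between $L_l$ and $L_{l+1}$ is at most $C\e_l$ for $l<i$. Likewise $L_0$ is within angle $C\e$ of $V$. Hence $Q_{h_{i+1}}\subset2Q_{h_i}$ lies within $C\e$ of $V$, and $(*)$ completes the induction.

The $L_l$ converge to a subspace $L$ complementary to $V^\perp$, and $Q_h\to\frac12B^L$ by $(*)$. Since $R_h\to\infty$, the set $D$ is invariant under translations in $L$. As $D\cap V^\perp$ is bounded, $D$ has the stated form with $L=\R^k$. In all cases $R_h^k\approx r_h^q$, that is, $r_h\approx h^{1/\gamma}$.

Now consider
\begin{equation}\label{aniso}
v^\lambda(x,y)=\lambda^{-\gamma}v(\lambda x,\lambda^\gamma y),\qquad\lambda\to\infty.
\end{equation}
By Corollary \ref{round}, $v^\lambda(\cdot,0)$ subconverges to $c_0|x|^\gamma$ for some $c_0>0$. Also $0\le v^\lambda(x,y)\le v^\lambda(x,0)+H_\Omega(y)$, and $v^\lambda(0,y)\to H_\Omega(y)$. So $v^\lambda$ subconverges to a finite convex function $v^\infty$, with conjugate $u^\infty(\xi,\eta)$. The domain of $u^\infty$ lies in $\R^k\times\overline\Omega$. It projects onto $\R^k$, and onto a dense subset of $\overline\Omega$. By convexity its interior is $\R^k\times\Omega$.

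The measure $\mathrm{MA}(v^\lambda)$ is $\lambda^{-q}$ times the image of $\mu$ under $(x,y)\mapsto(\lambda^{-1}x,\lambda^{-\gamma}y)$. Since $\gamma>1$, it converges to $\mu_L\otimes\delta_0$. Hence $\nabla_\eta u^\infty=0$ almost everywhere, and $v^\infty=c_0|x|^\gamma+H_\Omega(y)$. The identity $|\Omega|\,\mathrm{MA}(c_0|x|^\gamma)=\mu_L$ determines $c_0$. So the whole family converges, which is \eqref{asym}.
\end{proof}

Formula \eqref{asym} remains true if the graph of $u$ is translated and $\Omega$ is translated with it.

\section{Uniqueness for given asymptotics}

For $k=n$, it is remarked in \cite{Ch} that the method of \cite{CCK} gives uniqueness of asymptotically round translators. For $k<n$ the limit $v^\infty$ is singular, and we cannot linearize about it directly. We use a compactness argument based on measuring contact sets, in the spirit of \cite{CaG,Sa}.

\begin{theorem}\label{unique}
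Let $q<k\le n$. Let $v_1,v_2$ be smooth convex solutions of \eqref{dual} on $\R^n$ which satisfy \eqref{asym} with the same $c_0$ and the same bounded open convex set $\Omega\ni0$. Then $w=v_2-v_1$ is an affine function of $x$.
\end{theorem}

Let $\mathcal L_j=\operatorname{tr}\big((\nabla^2v_j)^{-1}\nabla^2\,\cdot\,\big)$. The arithmetic--geometric mean inequality gives $\mathcal L_1w\ge0\ge\mathcal L_2w$. We first show that $w$ is controlled by its values on $\Gamma=\{|y|\le\Lambda(1+|x|)\}$, for a suitable fixed $\Lambda$.

\begin{lemma}\label{barrier}
Suppose that $|w-\ell|\le M(r^\gamma+|x|^\gamma)$ on $\Gamma$, where $\ell$ is an affine function of $x$ and $M,r>0$. Then for all small $\e>0$,
\[
|w-\ell|\le CM\big(r^\gamma+|x|^\gamma+\e|y|+C_\e\big)\quad\text{on }\R^n.
\]
The constants are independent of $M$, $r$ and $\ell$, and $C$ is independent of $\e$.
\end{lemma}

\begin{proof}
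Fix $b$ with $\frac q{2k}<b<\frac q{k+q}$, and let
\[
\Psi=z\cdot\nabla v_1-v_1-b\,x\cdot\nabla_xv_1+\e v_1.
\]
Differentiating \eqref{dual} gives
\[
\mathcal L_1\Psi=q-2kb+\e n+(n-q)\frac{1+b|x|^2}{1+|z|^2}.
\]
This is negative outside $\Gamma$ if $\Lambda$ is large and $\e$ is small.

The rescalings \eqref{aniso} of $v_1(sx,ty)$ are convex in $(s,t)$, and their limit is differentiable at $(1,1)$. Hence $x\cdot\nabla_xv_1=\gamma c_0|x|^\gamma$ and $y\cdot\nabla_yv_1=H_\Omega(y)$, up to errors $o(|x|^\gamma+|y|)$. Since $\gamma-1-b\gamma>0$, after adding to $\Psi$ a constant depending on $\e$ we have
\[
c(|x|^\gamma+\e|y|)\le\Psi\le C(|x|^\gamma+\e|y|)+C_\e.
\]
The function $w-\ell-M(r^\gamma+\Psi/c)$ is nonpositive on $\Gamma$, tends to $-\infty$ at infinity, and is a strict subsolution outside $\Gamma$. So it is nonpositive everywhere. The lower bound follows by exchanging $v_1$ and $v_2$.
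\end{proof}

\begin{proof}[Proof of Theorem \ref{unique}]
Let
\[
m(r)=r^{-\gamma}\min_\ell\ \max_{\Gamma\cap\{|x|\le r\}}|w-\ell|,
\]
where $\ell$ ranges over affine functions of $x$, and let $\ell_r$ be a minimizer. By \eqref{asym}, $m(r)\to0$ as $r\to\infty$. If $m\equiv0$, then Lemma \ref{barrier} with $M\to0$ proves the theorem. Otherwise choose $r_i\to\infty$ with $0<m(r)\le2m(r_i)$ for all $r\ge r_i$. Summing the differences $\ell_{2r}-\ell_r$ over dyadic scales, and using $\gamma>1$, gives $|w-\ell_{r_i}|\le Cm(r_i)(r_i^\gamma+|x|^\gamma)$ on $\Gamma$. Put
\[
w_i(x,y)=\frac{(w-\ell_{r_i})(r_ix,r_i^\gamma y)}{m(r_i)\,r_i^\gamma}.
\]
By Lemma \ref{barrier}, $|w_i|\le C(1+|x|^\gamma+\e_i|y|)$ with $\e_i\to0$.

Pass to a subsequence along which the hypographs and the epigraphs of $w_i$ converge, with limit functions $w^+\ge w^-$. Thus $\limsup w_i(z_i)\le w^+(z)$ whenever $z_i\to z$, and $w_i(z_i)\to w^+(z)$ for some such sequence. The symmetric statement holds for $w^-$. Put $\omega^\pm(x)=w^\pm(x,0)$ and $\psi(x)=c_0|x|^\gamma$. We will show that $\omega^+=\omega^-$ is affine. This contradicts the normalization of $w_i$, since the rescaled sets $\Gamma\cap\{|x|\le r_i\}$ converge to $\overline B_1\times\{0\}$.

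\emph{Step 1: contact sets.} In the notation \eqref{aniso}, $v_1^{r_i}$ and $v_2^{r_i}$ have the same Monge--Amp\`ere measure $\nu_i$. Both converge to $v^\infty=\psi+H_\Omega$, so $\nu_i\to\nu_\infty=|\Omega|\,\mathrm{MA}(\psi)\otimes\delta_0$ weakly. For small $t>0$ let $F_i=v_1^{r_i}-tw_i$. Since $\mathcal L_1w\ge0$, we have $\det\nabla^2F_i\le\det\nabla^2v_1^{r_i}$ wherever $\nabla^2F_i\ge0$. By the area formula, for every Borel set $A$,
\begin{equation}\label{abp}
\big|\{p:F_i-p\cdot z\text{ attains its minimum in }A\}\big|\le\nu_i(A).
\end{equation}

For $p\in\R^k\times\Omega$ and large $i$, the minimum points exist and stay bounded, by \eqref{asym} and the bound on $w_i$. They accumulate only at minimum points of $v^\infty-tw^+-p\cdot z$. For almost every $p$ there is just one of these, say $z(p)$. By Fatou's lemma, $|\{p:z(p)\in A\}|\le\nu_\infty(A)$ for compact $A$. In particular $z(p)\in\{y=0\}$ for almost every $p=(\xi,\eta)$, and then $z(p)$ is the minimum point of $\psi-t\omega^+-\xi\cdot x$. So the convex envelope $\psi_t$ of $\psi-t\omega^+$ satisfies
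\begin{equation}\label{env}
\mathrm{MA}(\psi_t)\le\mathrm{MA}(\psi)\quad\text{on }\R^k.
\end{equation}
The same holds with $-\omega^-$ in place of $\omega^+$, using $v_2^{r_i}+tw_i$.

\emph{Step 2: $\omega^+=\omega^-$ almost everywhere.} Let $A\subset\R^k$ be compact, with $\omega^-<s<\omega^+$ on $A$ for some constant $s$. Let $O$ be a bounded neighbourhood of $A\times\{0\}$ in $\R^n$, and let $\Omega'\Subset\Omega$. For $x\in A$ and $p\in\{\nabla\psi(x)\}\times\Omega'$, the function $v^\infty-p\cdot z$ has its only minimum at $(x,0)$. So if $t$ is small, depending on $A$, $O$ and $\Omega'$, the minimum points $z_i$ of $F_i-p\cdot z$ eventually lie in $O$. Comparing with a sequence $z_i'\to(x,0)$ for which $w_i(z_i')\to\omega^+(x)$ shows that $\liminf w_i(z_i)\ge\omega^+(x)>s$. Using \eqref{abp} and letting $\Omega'\uparrow\Omega$, we get
\[
\liminf\nu_i(O\cap\{w_i>s\})\ge|\nabla\psi(A)|\,|\Omega|=\nu_\infty(A\times\{0\}).
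\]
The same bound holds for the disjoint set $O\cap\{w_i<s\}$. Hence $2\nu_\infty(A\times\{0\})\le\nu_\infty(\overline O)$. Shrinking $O$ gives $|A|=0$.

\emph{Step 3: the limiting equation.} Let $\mathcal L=\operatorname{tr}((\nabla^2\psi)^{-1}\nabla^2\,\cdot\,)$. Suppose a smooth function $\varphi$ touches $\omega^+$ from above at $x_0\ne0$, in a ball $B$ about $x_0$ whose closure avoids $0$, and that $\mathcal L\varphi(x_0)<0$. For small $t$, the function $\psi-t\varphi$ is uniformly convex in $B$, and its Hessian determinant at $x_0$ exceeds that of $\psi$. Its tangent planes at points near $x_0$ lie below $\psi-t\omega^+$ in $B$. For small $t$ they do so outside $B$ too, since $\psi$ is strictly convex and $|\omega^+|\le C(1+|x|^\gamma)$. Thus $\psi-t\varphi$ touches $\psi_t$ from below at $x_0$, which contradicts \eqref{env} and the comparison principle.

Hence $\omega^+$, and likewise $-\omega^-$, is a viscosity subsolution for $\mathcal L$ on $\R^k\setminus\{0\}$. They are then distributional subsolutions \cite{Is}, so by Step 2 both $\omega^\pm$ agree almost everywhere with a smooth solution $\omega$. The subsolutions $\omega^+-\omega$ and $\omega-\omega^-$ vanish almost everywhere, and are nonnegative by semicontinuity. By the local maximum principle they vanish on $\R^k\setminus\{0\}$.

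\emph{Step 4: classification of $\omega$.} If $k=1$, then $\omega$ is affine on each half-line. If $k\ge2$, expand $\omega$ in spherical harmonics. The coefficient of a harmonic of degree $j$ solves an Euler equation, whose exponents satisfy
\[
\frac{\lambda(\lambda-1)}{\gamma-1}+(k-1)\lambda=j(j+k-2).
\]
The left side equals $0$ at $\lambda=0$, and $k+q<2k$ at $\lambda=\gamma$. So for $j\ge2$ one exponent is negative and the other exceeds $\gamma$. For $j=1$ they are $1$ and a negative number. For $j=0$ they are $0$ and $\lambda_0=1-(k-1)(\gamma-1)<1$, with a logarithmic solution if $\lambda_0=0$. The bound $|\omega|\le C(1+|x|^\gamma)$ leaves only $\omega=a+b\cdot x+d|x|^{\lambda_0}$, with $d=0$ unless $\lambda_0>0$.

In either case, unless $\omega^+=\omega^-$ is affine on all of $\R^k$, one of the upper semicontinuous functions $\chi\in\{\omega^+,-\omega^-\}$ satisfies
\[
\chi(x)\le\chi(0)+b'\cdot x-\delta|x|
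\]
near $0$, for some $b'\in\R^k$ and $\delta>0$. For small $t$, the convex envelope of $\psi-t\chi$ then has a ball of radius $t\delta$ in its subdifferential at $0$. This contradicts \eqref{env}, since $\mathrm{MA}(\psi)$ has no atom.
\end{proof}

\section{Existence and classification}

\begin{proposition}\label{exist}
Let $q<1$ and $1\le k\le n$, and let $\Omega\subset\R^{n-k}$ be nonempty, bounded, open and convex. There is an $O(k)$-invariant translator with domain $\R^k\times\Omega$.
\end{proposition}

\begin{proof}
For $k=n$, and any $q>0$, take $v$ radial with $|B_{v'(r)}|=\mu(B_r)$. Now let $k<n$. Put $D_i=\{|\xi|<i\}\times\Omega$, and choose $\rho_i$ with $\mu(B_{\rho_i})=|D_i|$. By Brenier's theorem \cite{Br} there is a unique convex function $u_i$ on $D_i$, with infimum zero, whose gradient pushes Lebesgue measure to $\mu|_{B_{\rho_i}}$. It is $O(k)$-invariant, so its closure attains its minimum on $\{0\}\times\overline\Omega$. With that point as origin it is admissible. We estimate its level sets with $V=\R^k$ and $\tau=q/(k+q)$. The constants are independent of $i$.

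At the height $h^i=\rho_i\diam D_i$ we have $P_h=\overline{D_i}$, $r_h=\rho_i$ and $|F_h|=|\Omega|$. For $1\le h\le h^i$ we have $R_h\ge ch^\tau$. This is clear if $r_h<1$, and otherwise follows from $cr_h^q\le|P_h|\le CR_h^k$. By symmetry it follows that $\pi(Q_h)\supset\frac15B^V$ when $h$ exceeds a large constant $h_*$.

Descend through the heights $h=2^{-l}h^i\ge h_*$. Suppose $|F_{2h}|\ge\frac12|\Omega|$. Then $cR_{2h}^k\le|P_{2h}|\le Cr_{2h}^q$, so $R_{2h}\le Ch^\tau$ and $r_h\ge1$. Thus \eqref{fr} holds with $\e=Ch^{-\tau}$. Multiplying these inequalities shows, for $h_*$ large, that the supposition persists and
\begin{equation}\label{apr}
R_h\le Ch^\tau,\qquad|F_h|\ge(1-Ch^{-\tau\theta})|\Omega|.
\end{equation}
By monotonicity \eqref{apr} holds for all $h\ge2h_*$.

Return to the original coordinates. By the first bound, the conjugates of $u_i$ subconverge locally uniformly to a convex function $v$ with $\mathrm{MA}(v)=\mu$. Let $u$ be its conjugate. The closure of $\dom u$ is an $O(k)$-invariant convex subset of $\R^k\times\overline\Omega$ of infinite volume. By the second bound it contains $\{0\}\times\Omega$. So it equals $\R^k\times\overline\Omega$. In particular the graph of $v$ contains no line, so every contact set has an extreme point. By Caffarelli's theorems $v$ is strictly convex and smooth, and $u$ is the required translator.
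\end{proof}

We can now state the main result.

\begin{theorem}\label{main}
Let $n\ge2$ and $\frac13<\alpha<\frac12$.
\begin{enumerate}
\item[(i)] A nonempty convex open set in $\R^n$ is the domain of a translator if and only if, after a rotation, it is $\R^k\times\Omega$ with $1\le k\le n$ and $\Omega$ bounded.
\item[(ii)] Any two translators with domain $\R^k\times\Omega$ are related by $u_2(\xi,\eta)=u_1(\xi-b,\eta)+a$, with $a\in\R$ and $b\in\R^k$. Each is $O(k)$-invariant after such a translation.
\end{enumerate}
In particular, every entire translator is a translate of the rotationally symmetric one.
\end{theorem}

\begin{proof}
Part (i) is Theorem \ref{shape} with Proposition \ref{exist}. For (ii), translate so that $0\in\Omega$. By Theorem \ref{shape} the two conjugates satisfy \eqref{asym} with the same data. By Theorem \ref{unique} they differ by an affine function of $x$, which is the stated relation. The symmetry follows from Proposition \ref{exist}.
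\end{proof}

\section{Smaller powers and convergence to shrinking solitons}

For general $q$, the entropy supplies the non-collapsing hypothesis of Section \ref{s4}. In this section $\gamma=1+q/n$.

\begin{theorem}\label{rigid}
Let $\frac1{n+2}<\alpha<\frac12$, and let $u$ be a translator. If the inradius of $Q_h$ does not tend to zero as $h\to\infty$, then $u$ is entire and rotationally symmetric.
\end{theorem}

\begin{proof}
For large $h$ we have $|P_h|\ge cR_h$ and $|P_h|\ge c(h/R_h)^q$, so $Z\ge ch^{q/(1+q)}$. The last integral in \eqref{monoeq} is at most $CT^q+T^{-2}Z$ for every $T\ge1$. Choosing $T^{q+2}=Z$ gives $h\E'\ge-Ch^{-c}$. By Proposition \ref{compare}, $\E$ is bounded above along a sequence tending to infinity, and hence for all large $h$. Since $q<n$, the inradius of $Q_h$ is bounded below.

So Section \ref{s4} applies with $k=n$, and $r_h\approx h^{1/\gamma}$. By Corollary \ref{round}, $\lambda^{-\gamma}v(\lambda z)$ converges to the radial homogeneous solution of $\det\nabla^2\bar v=|z|^{q-n}$. Now apply Theorem \ref{unique} to $v$ and the radial solution of \eqref{dual}.
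\end{proof}

\begin{theorem}\label{sub}
Let $0<\alpha<\frac1{n+2}$, and let $u$ be a translator. As $h\to\infty$, the hypersurfaces $h^{-q/(n+q)}\{u=h\}$ converge smoothly to a closed, uniformly convex shrinking soliton of the flow by $K^{\alpha/(1-\alpha)}$ in $\R^n$.
\end{theorem}

To show that the limit is unique we follow Simon \cite{Si}, as Andrews \cite{A1} did for the parabolic problem. We use the following form of the \L ojasiewicz--Simon inequality \cite{FM}. Suppose the $L^2$ gradient of a functional $\mathcal F$ is a real analytic map $C^{2,1/2}(\mathbb S^{n-1})\to C^{0,1/2}(\mathbb S^{n-1})$ near a critical point $H_0$, and its derivative there is Fredholm of index zero. Then near $H_0$ we have $|\mathcal F(H)-\mathcal F(H_0)|^\vartheta\le C\|\operatorname{grad}\mathcal F(H)\|_{C^{0,1/2}}$, for some $\vartheta\in[\frac12,1)$.

\begin{proof}
Since $q>n$, \eqref{monoeq} shows that $\E$ is nondecreasing. By Proposition \ref{compare} the inradius of $Q_h$ is bounded below, and then $\E$ has a finite limit $\E_\infty$. By Corollary \ref{round}, the functions $v_s(z)=e^{-\gamma s}v(e^sz)$ subconverge as $s\to\infty$ to strictly convex solutions of $\det\nabla^2\bar v=|z|^{q-n}$. By interior estimates the convergence is smooth away from $0$. Each limit has constant entropy $\E_\infty$. So it equals $H^\gamma$, where by \eqref{hom} $H$ is the support function of a shrinking soliton. The set $\mathcal S$ of these $H$ is compact in $C^\infty(\mathbb S^{n-1})$. It remains to show that $\mathcal S$ is a single point.

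Let $W_s=z\cdot\nabla v_s$ and $M_s=\{W_s=\gamma\}$. Let $H_s$ be homogeneous of degree one and equal to $1$ on $M_s$. Then $H_s$ approaches $\mathcal S$ smoothly, and every point of $\mathcal S$ is a limit point of $H_s$. Put
\[
E(s)=\E_\infty-\E(\gamma e^{\gamma s}),\qquad d=d(s)=\big(E(s-1)-E(s+1)\big)^{1/2}+e^{-s}.
\]
The function $J=W_s-\gamma v_s$ has gradient $\nabla^2v_s\,z-\frac qn\nabla v_s$. Integrating \eqref{monoeq} gives $\|\nabla J\|_{L^2}\le Cd$ on a neighbourhood of $M_s$ of fixed size. Differentiating \eqref{dual} gives $\operatorname{tr}((\nabla^2v_s)^{-1}\nabla^2J)=O(e^{-2s})$ there, with all derivatives. By interior estimates, $J=c_s+O(d)$ in every $C^j$ norm near $M_s$, for a constant $c_s$.

Since $\partial_sW_s=z\cdot\nabla J$, it follows that $\partial_sH_s=O(d)$. Moreover $\tilde v=v_s+c_s/\gamma$ equals $1+O(d)$ on $M_s$, and $z\cdot\nabla\tilde v-\gamma\tilde v=O(d)$. Integrating along rays gives
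\begin{equation}\label{close}
\tilde v=H_s^\gamma+O(d)\quad\text{in }C^3\text{ near }M_s.
\end{equation}

Consider the scale invariant form of the entropy of \cite{AGN}, with base point $0$:
\[
\mathcal F(H)=-\frac1q\log I(H)-\frac1n\log\mathcal V(H),\quad I=\frac1q\int_{\mathbb S^{n-1}}H^{-q},\quad\mathcal V=\frac1n\int_{\mathbb S^{n-1}}HS[H].
\]
Its gradient $H^{-1-q}/(qI)-S[H]/(n\mathcal V)$ is analytic and vanishes on $\mathcal S$. The derivative of the gradient there is an elliptic operator plus one of finite rank. By \eqref{close}, \eqref{dual} and \eqref{hom}, the gradient at $H_s$ is $O(d)$ in $C^1$.

We compute $Z_s=e^{-qs}Z(\gamma e^{\gamma s})$ in two ways. It is the integral of $(e^{-2s}+|z|^2)^{(q-n)/2}$ over $\{H_s\le1\}$. Since $q>n\ge2$, this is $I(H_s)+O(e^{-2s})$. It is also the volume enclosed by $\nabla v_s(M_s)$. The map $\nabla(H_s^\gamma)$ sends $M_s$ to a convex hypersurface enclosing volume $\gamma^n\mathcal V(H_s)$, with normal $z/|z|$ at the image of $z$. On $M_s$, the difference $\nabla v_s-\nabla(H_s^\gamma)$ is $O(d)$ in $C^1$. It is also orthogonal to $z$, because both gradients have inner product $\gamma$ with $z$. So the first variation of volume vanishes, and $Z_s=\gamma^n\mathcal V(H_s)+O(d^2)$. Together these give
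\[
\E(\gamma e^{\gamma s})=\kappa\mathcal F(H_s)+O(d^2).
\]
In particular $\kappa\mathcal F=\E_\infty$ on $\mathcal S$. The \L ojasiewicz--Simon inequality and the compactness of $\mathcal S$ now yield $E(s)^\vartheta\le Cd(s)$ for all large $s$, with a fixed $\vartheta\in[\frac12,1)$.

For large $s$ let $a_l=E(s+2l)+e^{-2(s+2l)}$. Then
\[
a_{l+1}^{2\vartheta}+d(s+2l+1)^2\le C(a_l-a_{l+1}).
\]
Treating the cases $a_{l+1}\ge a_l/2$ and $a_{l+1}<a_l/2$ separately, we find that $(a_l-a_{l+1})^{1/2}\le C(a_l^{1-\vartheta}-a_{l+1}^{1-\vartheta})$. So $\sum_ld(s+2l+1)$ is bounded uniformly in $s$, and $d$ is integrable. Since $\partial_sH_s=O(d)$, the functions $H_s$ converge.
\end{proof}

\end{document}
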